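\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ls}{\lesssim}

\title{Optimal Convergence Rate toward BV Entropy Solutions\\ for the Jin--Xin Relaxation of Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the convergence rate of the Jin--Xin relaxation approximation of a strictly hyperbolic $n\times n$ system of conservation laws, for arbitrary equilibrium data of small total variation. When all characteristic fields are genuinely nonlinear, an $L^1$ estimate and time-weighted $L^2$ estimates for the adjoint system bound the $L^1$ error by $C\,\TV(u_0)\sqrt{\varepsilon t}$. When some fields are linearly degenerate, a further gradient correction and an inequality of Nash type give the same bound. The bound is optimal for every such system. The entropy solution may contain infinitely many interacting shocks and contact discontinuities.
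\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

We study the relaxation system of Jin and Xin \cite{JX},
\begin{equation}\label{JX}
\begin{cases}
u_t+v_x=0,\\
v_t+u_x=\varepsilon^{-1}\bigl(f(u)-v\bigr),
\end{cases}
\qquad u,v\in\R^n,\quad t>0,\quad x\in\R,
\end{equation}
with equilibrium data
\begin{equation}\label{data}
(u,v)(0,x)=\bigl(u_0(x),f(u_0(x))\bigr),
\end{equation}
where, for a fixed state $u^*$ and a small number $\delta>0$,
\begin{equation}\label{small}
u_0(-\infty)=u^*,\qquad \TV(u_0)\le\delta .
\end{equation}
The flux $f$ is smooth. Near $u^*$, the eigenvalues of $A=Df$ are assumed to be real, distinct and sub-characteristic:
\begin{equation}\label{sub}
-1<\lambda_1(u)<\dots<\lambda_n(u)<1 .
\end{equation}
Let $r_i$ be unit right eigenvectors, $l_i$ the dual left eigenvectors, and $\kappa_i=D\lambda_i\,r_i$. Each field is assumed to be either genuinely nonlinear or linearly degenerate, that is,
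\begin{equation}\label{Lax}
\kappa_i>0\qquad\text{or}\qquad\kappa_i\equiv0 .
\end{equation}
The Euler equations of an ideal gas are the basic example.

Let $(u^\varepsilon,v^\varepsilon)$ denote the solution. Its first component solves the damped wave system
\begin{equation}\label{wave}
u_t+f(u)_x=\varepsilon(u_{xx}-u_{tt}).
\end{equation}
Our question is how fast $u^\varepsilon(t)$ approaches the entropy solution $\cS_tu_0$ of
\begin{equation}\label{CL}
u_t+f(u)_x=0,\qquad u(0)=u_0 .
\end{equation}

For the viscous approximation, in which $u_{tt}$ is absent, Kuznetsov \cite{Ku} proved the rate $\sqrt\varepsilon$ for scalar laws. Goodman and Xin \cite{GX} treated systems with finitely many non-interacting shocks, and Bianchini and Bressan \cite{BB} proved convergence for all small BV data. Bressan and Yang \cite{BY} then obtained the rate $(1+t)\sqrt\varepsilon\,|\ln\varepsilon|$ for genuinely nonlinear systems. Bressan, Huang, Wang and Yang \cite{BHWY} obtained $(1+t)\varepsilon^{1/4}$ under \eqref{Lax}.

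For the scalar Jin--Xin model, Natalini \cite{Na} proved convergence by means of the $L^1$ contraction. Error estimates for scalar relaxation models can be found in \cite{KaT,KuT,Te}. Recently He, Huang, Wang and Xu \cite{HHWX} derived time-decay rates of the scalar model toward rarefaction and viscous contact waves. For systems, the limit has been justified for smooth solutions \cite{Tz}, for piecewise smooth solutions \cite{Xu}, and, without a rate, by compensated compactness \cite{Se}. The closest earlier result is due to Bianchini \cite{Bi}, who proved uniform BV bounds, $L^1$ stability and convergence for sufficiently smooth data of small variation. That theorem gives no rate, and Bressan's survey \cite[Section 3]{Br2} records that the rate has not been studied in detail. We know of no published rate for general BV solutions of systems.

We prove, under \eqref{data}--\eqref{Lax}, that
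\begin{equation}\label{main}
\|u^\varepsilon(t)-\cS_tu_0\|_{L^1}+\|v^\varepsilon(t)-f(\cS_tu_0)\|_{L^1}\le C\delta\sqrt{\varepsilon t}
\qquad\text{for all }\varepsilon,t>0 .
\end{equation}
Theorem \ref{T1} covers genuinely nonlinear systems. Theorem \ref{T2} allows linearly degenerate fields, and shows that \eqref{main} is optimal on the class \eqref{small} for every flux considered.

The proof resembles the scheme of \cite{HHWX}, from which we take the use of time weights. There, gradient corrections reduce the residual in the equations for the Riemann invariants, and the resulting $L^1$ bound pays for the lowest-order term in two successive time-weighted $L^2$ estimates. Our proof has four parts. First, a general BV solution has no explicit profile to compare with, so we estimate $\partial_\varepsilon u^\varepsilon$ by duality, as Evans \cite{Ev} did for Hamilton--Jacobi equations (see also \cite{Ta}). The $L^1$ bound becomes an $L^\infty$ bound for an adjoint solution $\Phi$, and it remains to show that $\nabla\Phi$ decays like $(T-t)^{-1/2}$ on average over the waves. Second, an $L^2$ estimate for $\Phi$, weighted by the rarefaction waves, gives this decay on rarefactions. Third, after a gradient correction, an $L^2$ estimate for $\nabla\Phi$ gives it on shocks and at crossings of different families. Finally, contact waves require a second correction and a concave weight, which we control by an inequality of Nash type.

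\section{Preliminaries}

The constants $C,c>0$, and those implied by $\ls$ and $O(\cdot)$, depend only on $f$ and $u^*$. Rescaling $(t,x)$ by $\varepsilon$ preserves \eqref{small}, so we take $\varepsilon=1$ whenever $\varepsilon$ is not displayed. We write $D_\pm=\partial_t\pm\partial_x$ and $\lambda_i^*=\lambda_i(u^*)$. Two known results are used.

\begin{lemma}[Travelling waves {\cite[Section 4]{BB}}]\label{TW}
For each $i$ there is a smooth unit vector $\tilde r_i(u,\vartheta,\sigma)$, defined near $(u^*,0,\lambda_i^*)$, such that $\tilde r_i(u,0,\sigma)=r_i(u)$ and, with $\tilde\lambda=\langle\tilde r_i,A\tilde r_i\rangle$,
\begin{equation}\label{cm}
(A-\tilde\lambda)\tilde r_i-\vartheta\bigl(\partial_u\tilde r_i\,\tilde r_i+(\tilde\lambda-\sigma)\partial_\vartheta\tilde r_i\bigr)=0 .
\end{equation}
\end{lemma}

\begin{lemma}[The relaxation limit \cite{Br1,BB,Bi}]\label{limit}
For small $\delta$ and data satisfying \eqref{small}, the entropy solution $\cS_tu_0$ of \eqref{CL}, defined as the limit of front tracking approximations, depends continuously on $u_0$ in $L^1_{\rm loc}$. If moreover $u_0'\in C_c^\infty$, then $u^\varepsilon(t)\to\cS_tu_0$ in $L^1_{\rm loc}$ as $\varepsilon\to0$.
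\end{lemma}

The second lemma serves only to identify the limit.

\subsection{Scalar systems with two velocities}

A \emph{speed} is a Lipschitz function $\lambda(t,x)$ with $|\lambda|\le1-c$. For a speed $\lambda$ and pairs $z=(z^+,z^-)$, $\tilde z=(\tilde z^+,\tilde z^-)$, put
\[
m^\pm=\frac{1\pm\lambda}2,\qquad Q_\lambda z=m^+z^--m^-z^+,\qquad |z|=|z^+|+|z^-|,\qquad z\wedge\tilde z=z^+\tilde z^--z^-\tilde z^+ .
\]
We consider compactly supported Lipschitz solutions, on a strip $[t_0,T]\times\R$, of
\begin{equation}\label{sc}
D_\pm z^\pm=\pm Q_\lambda z+s^\pm ,
\end{equation}
and set $[z]=\|z(t_0)\|_{L^1}+\iint|s|$. Double integrals are over the strip, and identities hold almost everywhere. Multiplication by $\sgn z^\pm$ gives
\begin{equation}\label{kato}
D_\pm|z^\pm|\le m^\pm|z^\mp|-m^\mp|z^\pm|+|s^\pm| .
\end{equation}

\begin{lemma}[Waves of one family]\label{same}
Let $z,\tilde z$ solve \eqref{sc} with the same speed and with sources $s,\tilde s$. Then
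\[
\sup_t\|z(t)\|_{L^1}+\iint_{\{z^+z^-\le0\}}|z|\ls[z],\qquad \iint|z\wedge\tilde z|\ls[z][\tilde z].
\]
\end{lemma}

\begin{proof}
By \eqref{kato}, $D_+|z^+|+D_-|z^-|\le|s|$. Where $z^+z^-<0$, the left side is at most $|s|-c|z|$. On $\{z^\pm=0\}$ we have $D_\pm z^\pm=0$, hence $|z|\ls|s|$. This proves the first estimate.

For signs $\alpha,\beta$ and $x<y$, let $Z^{\alpha\beta}=z^\alpha(x)\tilde z^\beta(y)-\tilde z^\alpha(x)z^\beta(y)$. Then
\[
(\partial_t+\alpha\partial_x+\beta\partial_y)Z^{\alpha\beta}
=m^\alpha(x)Z^{-\alpha,\beta}+m^\beta(y)Z^{\alpha,-\beta}-\bigl(m^{-\alpha}(x)+m^{-\beta}(y)\bigr)Z^{\alpha\beta}+S^{\alpha\beta},
\]
where $Z(t_0)$ and $S$ have $L^1$ norms $O([z][\tilde z])$. Without sources, this system preserves positivity, and it conserves mass except through the diagonal. There $Z^{+-}$ leaves with trace $W=z\wedge\tilde z$, the component $Z^{-+}$ enters with trace $-W$, and the other two components are tangent.

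Let $\cK$ map an entering trace to the leaving trace, for zero data and source. We extend $\lambda$ to all later times. Then $\cK$ is a causal positive contraction of $L^1((t_0,\infty)\times\R)$. By linearity and the balance of mass,
\begin{equation}\label{ren}
W=W_0-\cK W\quad\text{for }t<T,\qquad \|W_0\|_{L^1}\ls[z][\tilde z].
\end{equation}

In the Duhamel series for $\cK$, keep only the paths on which each of $x,y$ reverses its velocity exactly once, after times $\tau_1,\tau_2$. For $\omega\ge0$ this gives
\[
\cK\omega(t,x)\ge c\int_0^\infty\!\!\int_0^\infty e^{-2(\tau_1+\tau_2)}\,\omega(t-\tau_1-\tau_2,\,x+\tau_1-\tau_2)\,d\tau_1d\tau_2 .
\]
Hence $\cK^2$ has a lower bound of the same form with density $c^2\tau_1\tau_2e^{-2(\tau_1+\tau_2)}$. So $\cK$ and $\cK^2$ dominate a common positive convolution operator of mass $c_1>0$. Subtracting it from both gives $\|\cK-\cK^2\|\le2-2c_1$. Now \eqref{ren} implies
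\[
W=W_0-\tfrac12\cK W_0-\tfrac12(\cK-\cK^2)W ,
\]
and therefore $c_1\|W\|_{L^1}\le\frac32\|W_0\|_{L^1}$ on the strip.
\end{proof}

Estimates of $z\wedge\tilde z$ originate in Bianchini's work \cite{Bi0,Bi}. The comparison of $\cK$ with $\cK^2$ is borrowed from the zero--two law for Markov operators \cite{OS}.

Next define
\[
L^\pm\beta=D_\pm\beta^\pm+m^\mp(\beta^\pm-\beta^\mp),\qquad
\check L^\pm\beta=-D_\pm\beta^\pm+m^\mp(\beta^\pm-\beta^\mp).
\]
These operators obey the comparison principle forward and backward in time, respectively.

\begin{lemma}[Waves of different families]\label{trans}
Let $z$ solve \eqref{sc} with a speed $\lambda'$ whose range is at distance at least $c$ from the range of $\lambda$. If $L^\pm\beta=|z|$ and $\beta(t_0)=0$, or if $\check L^\pm\beta=|z|$ and $\beta(T)=0$, then
\[
0\le\beta^\pm\ls[z]+\|z\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Fix a small $\gamma>0$. Let $k\ge0$ be bounded, with $|k'(y)|=e^{-\gamma|y|}$ and $(\lambda-\lambda')k'<0$. Set
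\[
V=\sum_\pm\int k(x-y\mp1)|z^\pm(t,y)|\,dy-\|k\|_{L^\infty}\int_{t_0}^t\|s\|_{L^1}\,dt',\qquad
N=\int e^{-\gamma|x-y|}|z(t,y)|\,dy .
\]
Then $|V|\ls[z]$ and $|V_{xx}|\ls\gamma N$. By \eqref{kato} and Taylor's formula, for any value $\bar\lambda$ of $\lambda$,
\[
V_t+\bar\lambda V_x\le\sum_\pm\int(\bar\lambda-\lambda')k'(x-y\mp1)|z^\pm|\,dy+C\gamma N\le-cN .
\]
Another Taylor expansion shows that $W^\pm=C[z]-V(t,x\mp1)\ge0$ satisfies $L^\pm W\ge cN$. This used only the range of $\lambda$, so it also applies to time translates of $V$. Thus the solution with source $N(t-\tau,x)$, taken to be zero for $t-\tau<t_0$, is $O([z])$ uniformly in $\tau\ge0$.

Now solve $(D_\pm+m^\mp)\beta_0^\pm=|z|$ and $(D_\pm+m^\mp)\beta_1^\pm=m^\mp\beta_0^\mp$ with zero data. Both solutions are $O(\|z\|_{L^\infty})$. Integration along the two characteristics gives
\[
L^\pm(\beta-\beta_0-\beta_1)=m^\mp\beta_1^\mp
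\ls\int_0^\infty\!e^{-c\tau}\!\int_{|y|\le\tau}\!|z(t-\tau,x-y)|\,dy\,d\tau
\ls\int_0^\infty\!e^{-(c-\gamma)\tau}N(t-\tau,x)\,d\tau .
\]
For $\gamma<c$, superposition proves the claim. For $\check L$, use $W^\pm=C[z]+V(t,x\pm1)$ and the translates $t+\tau$.
\end{proof}

\subsection{Global existence and uniform bounds}

With $M^\pm=(I\pm A(u))/2$, the linearization of \eqref{JX} in the Riemann invariants $U^\pm=(u\pm v)/2$ is
\begin{equation}\label{lin}
D_\pm z^\pm=M^\pm z^\mp-M^\mp z^\pm .
\end{equation}
For data that are smooth on the scale $\varepsilon$, the next lemma is essentially due to Bianchini \cite{Bi}. We prove it because we need constants that depend on the total variation alone. The separate decomposition of the two Riemann invariants along travelling waves is his.

\begin{lemma}[Global existence and uniform bounds]\label{BV}
Assume \eqref{data}--\eqref{sub}, with $u_0'\in C_c^\infty$ and $\delta$ small. Then the solution is global and smooth. There are speeds $\tilde\lambda_i$, scalar pairs $p_i=(p_i^+,p_i^-)$ and a function $\zeta$ with the following properties. On each finite strip $p_i$ and $\zeta$ are Lipschitz and compactly supported. With $|p|=\sum_j|p_j|$ and $\hat p_i=\sum_{j\ne i}|p_j|$,
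\begin{gather}
D_\pm u=\pm2\sum_jp_j^\mp r_j(u)+O(|p|^2+|\zeta|),\label{B1}\\
D_\pm p_i^\pm=\pm Q_{\tilde\lambda_i}p_i+s_i^\pm,\qquad|\tilde\lambda_i-\lambda_i(u)|\ls|p_i|,\label{B2}\\
\sup_{t\ge0}\bigl(\|p\|_{L^1}+\|p\|_{L^\infty}+e^{ct}\|\zeta\|_{L^1}\bigr)+\sum_i\int_0^\infty\!\!\int\bigl(|s_i|+|p_i|\hat p_i\bigr)\ls\delta .\label{B3}
\end{gather}
Moreover, smooth compactly supported solutions of \eqref{lin} satisfy
\begin{equation}\label{B4}
\|z(T)\|_{L^1}\ls\|z(t_0)\|_{L^1},\qquad0\le t_0\le T .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Removal of the rough part.}
Put $R=(f(u)-v)/2$. Then $D_\pm U^\pm=\pm R$ and $D_\pm u=\pm2U_x^\mp$, and both $U_x$ and $U_t$ solve \eqref{lin}. Define
\[
D_\pm\zeta^\pm=-M^\mp\zeta^\pm,\quad\zeta^\pm(0)=U_x^\pm(0),\qquad p^\pm=U_x^\pm-\zeta^\pm,\qquad q^\pm=U_t^\pm\pm\zeta^\pm .
\]
The pairs $p,q$ vanish at $t=0$ and solve \eqref{lin} with a forcing $O(|\zeta^\mp|)$ in the equation for $D_\pm$. Also,
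\begin{equation}\label{con}
p^++q^+=p^--q^-=R .
\end{equation}
While $u$ stays near $u^*$, the matrices $M^\pm$ are uniformly positive for the inner product that makes the $r_i(u^*)$ orthonormal. Hence
\begin{equation}\label{zeta}
|\zeta^\pm(t,x)|\ls e^{-ct}|u_0'(x\mp t)| .
\end{equation}
Let $E^\pm=\pm\frac14\bigl(u-u^*\pm(f(u)-f(u^*))\bigr)$. Then $(D_\pm+M^\mp)(p^\pm-E^\pm)=-M^\mp E^\pm$. Together with \eqref{con}, this gives
\begin{equation}\label{sup}
\sup\bigl(|u-u^*|+|p^\pm|+|q^\pm|\bigr)\ls\sup_t\|U_x(t)\|_{L^1}.
\end{equation}

\emph{Step 2. Decomposition.}
Fix a small $\sigma_0>0$. Choose a smooth $\theta_i:\R\to[\lambda_i^*-2\sigma_0,\lambda_i^*+2\sigma_0]$ with $\theta_i(\sigma)=\sigma$ for $|\sigma-\lambda_i^*|\le\sigma_0$ and $\theta_i(\sigma)=\lambda_i^*$ for large $|\sigma|$. For small $\omega\in\R^2$ set
\[
r_i^\pm(u,\omega)=\tilde r_i\bigl(u,2(1\mp\sigma)\omega_1,\sigma\bigr),\qquad\sigma=\theta_i(-\omega_2/\omega_1),
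\]
with $r_i^\pm=r_i(u)$ when $\omega_1=0$. Then
\[
|r_i^\pm-r_i|\ls|\omega_1|,\qquad|\partial_\omega r_i^\pm|\ls1,\qquad|\partial_\omega^2r_i^\pm|\ls|\omega|^{-1},
\]
and likewise for the $u$-derivatives. The map $(\omega_i)_i\mapsto\sum_ir_i^\pm(u,\omega_i)\otimes\omega_i$ is $C^1$, with invertible differential at $0$. So there are $C^1$ functions $X_i^\pm=(p_i^\pm,q_i^\pm)$ such that
\[
p^\pm=\sum_ip_i^\pm r_i^\pm,\qquad q^\pm=\sum_iq_i^\pm r_i^\pm,\qquad r_i^\pm=r_i^\pm(u,X_i^\pm).
\]
Put $\tilde\lambda_i=\langle r_i^+,Ar_i^+\rangle$ and $\tilde m_i^\pm=(1\pm\tilde\lambda_i)/2$. Write $X_i=(X_i^+,X_i^-)\in\R^4$ and $\hat X_i=\sum_{j\ne i}|X_j|$.

Let $z$ solve \eqref{lin} with a forcing $F^\pm$. Write $z^\pm=\sum_iz_i^\pm r_i^\pm$, and define $s_i^\pm[z]$ by
\[
D_\pm z_i^\pm=\pm Q_{\tilde\lambda_i}z_i+s_i^\pm[z].
\]
Set $[z]=\sum_i[z_i]$ and $s[X]=(s[p],s[q])$. With $s_i=s_i[p]$, we already have \eqref{B1} and \eqref{B2}.

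We work on an interval $[0,T]$ on which this construction is defined and $\delta_1=\delta+[p]+[q]$ is small. By Lemma \ref{same}, \eqref{zeta} and \eqref{sup}, the norms $\|X(t)\|_{L^1}$, $\|X\|_{L^\infty}$ and $\|u-u^*\|_{L^\infty}$ are $O(\delta_1)$.

\emph{Step 3. The sources.}
Substitute the decomposition in \eqref{lin} and expand $D_\pm r_i^\pm$ by the chain rule, with $\partial_\omega r_i^\pm=0$ on $\{X_i^\pm=0\}$. We obtain
\begin{equation}\label{src}
\sum_is_i^\pm[z]r_i^\pm=F^\pm+\sum_iB_i^\pm z_i+\sum_iO\Bigl(|z_i^\pm|\bigl(\hat X_i+|\zeta^\mp|+|s_i^\pm[X]|\bigr)\Bigr),
\end{equation}
where
\[
B_i^\pm z_i=(M^\pm r_i^\mp-\tilde m_i^\pm r_i^\pm)z_i^\mp-\Bigl((M^\mp-\tilde m_i^\mp)r_i^\pm\pm2p_i^\mp\,\partial_ur_i^\pm\,r_i^\mp\pm\partial_\omega r_i^\pm\,Q_{\tilde\lambda_i}X_i\Bigr)z_i^\pm .
\]
The linear maps $B_i^\pm$ depend only on $(u,X_i)$ and are $O(|X_i|)$. Let $d_i$ be the distance of $X_i$ from the cone
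\[
\Gamma_i=\bigl\{X_i:\ X_i^\pm=\nu(1\pm\sigma)(1,-\sigma),\ \nu\in\R,\ |\sigma-\lambda_i^*|\le\sigma_0\bigr\}.
\]
On $\Gamma_i$ we have $r_i^+=r_i^-=\tilde r_i(u,2\nu(1-\sigma^2),\sigma)$ and $Q_{\tilde\lambda_i}X_i=\nu(\tilde\lambda_i-\sigma)(1,-\sigma)$. Hence $B_i^\pm p_i$ equals $\pm\nu$ times the left side of \eqref{cm}, and vanishes. It follows that $|B_i^\pm z_i|\ls|z_i\wedge p_i|$ on $\Gamma_i$.

Where $d_i\le c|X_i|$, both $|X_i^\pm|$ are comparable to $|X_i|$, so $B_i^\pm$ has bounded derivatives in $X_i$. Elsewhere $|B_i^\pm|\ls d_i$. Therefore
\begin{equation}\label{Bz}
|B_i^\pm z_i|\ls\Lambda_i+|z_i|d_i,\qquad\Lambda_i:=|z_i\wedge p_i|+|z_i\wedge q_i| .
\end{equation}
Since $p_i\wedge q_i=0$ on $\Gamma_i$, we have $|p_i\wedge q_i|\ls|X_i|d_i$. Taking $z=p,q$ in \eqref{src} and absorbing the last term gives
\[
|s^\pm[X]|\ls|\zeta^\mp|+\sum_j|X_j|(d_j+\hat X_j).
\]
Next let $\mu_i=p_i^++q_i^+-p_i^-+q_i^-$. By \eqref{con}, $\sum_i\mu_ir_i^+=\sum_j(p_j^--q_j^-)(r_j^--r_j^+)$, and $|r_j^+-r_j^-|\ls d_j$. Thus, for every $i$,
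\begin{equation}\label{sX}
|s^\pm[X]|\ls|\zeta^\mp|+\delta_1(d_i+\hat X_i),\qquad|\mu_i|\ls\delta_1(d_i+\hat X_i).
\end{equation}
Returning to \eqref{src}, we find
\begin{equation}\label{sz}
|s[z]|\ls|F|+\sum_i\bigl(I_i+|z_i|d_i\bigr),\qquad I_i:=\Lambda_i+|z_i|\hat X_i+\sum_\pm|z_i^\pm||\zeta^\mp| .
\end{equation}

We claim that, on any strip $[t_0,T]\times\R$,
\begin{equation}\label{Ii}
\iint I_i\ls\delta_1[z].
\end{equation}
For $\Lambda_i$ this is Lemma \ref{same}. For the second term, solve $\check L^\pm\beta=\hat X_i$, $\beta(T)=0$, with speed $\tilde\lambda_i$. Lemma \ref{trans} gives $\beta^\pm\ls\delta_1$, and we integrate the following consequence of \eqref{kato}:
\[
\sum_\pm D_\pm(\beta^\pm|z_i^\pm|)\le-\hat X_i|z_i|+C\delta_1|s_i[z]| .
\]
By \eqref{zeta}, the integral of $|z_i^\pm||\zeta^\mp|$ is at most
\[
C\delta\int\sup_te^{-ct}|z_i^\pm(t,x\pm t)|\,dx\ls\delta\Bigl(\|z_i(t_0)\|_{L^1}+\iint e^{-ct}\bigl(|z_i|+|s_i[z]|\bigr)\Bigr)\ls\delta[z].
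\]

\emph{Step 4. The distance to $\Gamma_i$.}
We drop the index $i$ and write $Q=Q_{\tilde\lambda}$. The function
\[
\ell(\omega)=\bigl(|\omega_2+\lambda^*\omega_1|-\sigma_0|\omega_1|\bigr)_+
\]
is even, piecewise linear and homogeneous of degree one. Since $z^\pm QX-X^\pm Qz=O(\Lambda)$, Euler's relation gives
\[
D_\pm\bigl(|z^\pm|\ell(X^\pm)\bigr)=\pm2\sgn(z^\pm)\,\ell(X^\pm)\,Qz+O(\mathcal E),\qquad
\mathcal E=\Lambda+\delta_1|s[z]|+\sum_\pm|z^\pm||s^\pm[X]| .
\]
Where $z\ne0$, write $z=\varrho\hat z$ with $\varrho>0$ and $\hat z$ a Euclidean unit vector. Put
\[
\omega=\hat z^+X^++\hat z^-X^-,\qquad m_*^\pm=\frac{1\pm\lambda^*}2,\qquad\varpi=m_*^-\hat z^+-m_*^+\hat z^- .
\]
Then $X^\pm=\hat z^\pm\omega+O(\Lambda/\varrho)$ and $Qz=-\varrho(\varpi+O(\delta_1))$. Consequently
\begin{gather}
\sum_\pm m_*^\mp D_\pm\bigl(|z^\pm|\ell(X^\pm)\bigr)=-2\varrho\,\ell(\omega)\,\varpi\bigl(\varpi+O(\delta_1)\bigr)+O(\mathcal E),\label{en}\\
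(\omega_2+\lambda^*\omega_1)(\hat z^++\hat z^-)+2\varpi\omega_1=\mu+O(\Lambda/\varrho).\label{mu}
\end{gather}
If $|\varpi|\le\sigma_0/4$, then $|\hat z^++\hat z^-|\ge\frac12$, and \eqref{mu} gives $\ell(\omega)\ls|\mu|+\Lambda/\varrho$. Otherwise $\varpi(\varpi+O(\delta_1))\ge c$. In both cases the right side of \eqref{en} is at most $-c\varrho\ell(\omega)+C(\varrho|\mu|+\mathcal E)$.

We also have $d\ls\ell(\omega)+|\mu|+\Lambda/\varrho$. Indeed, a change of $\omega_2$ by $\ell(\omega)$ turns $\omega$ into $\omega_1(1,-\sigma)$ with $|\sigma-\lambda^*|\le\sigma_0$. By \eqref{mu},
\[
(1-\sigma)\hat z^+\omega_1-(1+\sigma)\hat z^-\omega_1=O\bigl(\ell(\omega)+|\mu|+\Lambda/\varrho\bigr),
\]
so a change of $\hat z^+\omega_1$ of this size leads to a point of $\Gamma$.

Now integrate \eqref{en}. The boundary terms are $O(\delta_1[z])$. Using \eqref{sX} and \eqref{Ii}, and absorbing $C\delta_1\iint|z_i|d_i$, we get
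\begin{equation}\label{di}
\iint|z_i|d_i\ls\delta_1[z].
\end{equation}

\emph{Step 5. Conclusion.}
For small $\delta_1$, estimates \eqref{sz}, \eqref{Ii} and \eqref{di} give
\[
[z]\ls\|z(t_0)\|_{L^1}+\iint|F| .
\]
With $z=p,q$ this yields $\delta_1\ls\delta$. The quantity $\delta_1$ is continuous in $T$ and equals $\delta$ at $T=0$, and a smooth solution of the semilinear system \eqref{JX} persists while it is bounded. So the bounds hold for all $T$. Then \eqref{zeta} and \eqref{Ii} complete \eqref{B3}, and $F=0$ gives \eqref{B4}.
\end{proof}

\section{The genuinely nonlinear case}

The lemmas of this section concern one family at a time and remain valid when other families are linearly degenerate. They refer to the solution of Lemma \ref{BV}.

\subsection{The rarefaction waves}

Fix a strip $[t_0,T]\times\R$ with $t_0\ge0$ and $H:=T-t_0\ge1$. The symbol $\N$ stands for any function with $\iint|\N|\ls\delta$ on this strip. For a fixed family $i$, the symbols $m^\pm$, $Q$ and $L^\pm$ refer to the speed $\lambda_i(u)$, and
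\[
P^\pm=p_i^\pm/m^\pm,\qquad P=\max(|P^+|,|P^-|),\qquad\Delta=P^+-P^-,\qquad r_i'=Dr_i\,r_i .
\]
Thus $P$ is comparable to $|p_i|$, and $P\ls\delta$. Lemmas \ref{same} and \ref{BV} give
\begin{gather}
D_\pm p_i^\pm=\pm(Qp_i+b)+\N,\qquad Qp_i=-m^+m^-\Delta,\qquad|b|\ls P^2,\label{p1}\\
D_\pm m^\pm=\kappa_ip_i^\mp+O(\hat p_i+P^2)+\N,\qquad D_\pm r_i=\pm2p_i^\mp r_i'+O(\hat p_i+P^2)+\N,\label{p2}\\
P\hat p_i=\N,\qquad P\,\mathbf 1_{\{P^+P^-\le0\}}=\N .\label{p3}
\end{gather}
Let $g$ be continuous with $g(0)=0$, and $C^1$ with $|g'|\ls1$ on a punctured neighbourhood of $0$. Then
\begin{equation}\label{chain}
D_\pm\bigl(m^\pm g(P^\pm)\bigr)=\pm g'(P^\pm)(b-m^+m^-\Delta)+\bigl(g(P^\pm)-P^\pm g'(P^\pm)\bigr)D_\pm m^\pm+\N .
\end{equation}
By \eqref{p3}, every term here is of type $\N$ on $\{P^+P^-\le0\}$.

We call a Lipschitz pair $\rho^\pm\ge0$ an \emph{admissible weight} for the family $i$ if $|\rho|\ls P$ and
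\begin{equation}\label{adm}
D_\pm\rho^\pm=\pm(Q\rho+E)+\N,\quad|E|\ls|\rho|P,\qquad\rho^+p_i^--\rho^-p_i^+=\N,\qquad|\rho|P^2=\N .
\end{equation}

\begin{lemma}[Properties of the rarefaction waves]\label{rar}
If $\kappa_i>0$, then $\rho_i^\pm=\max(p_i^\pm,0)$ is an admissible weight.
\end{lemma}

\begin{proof}
By \eqref{p3}, only the set $\Omega=\{P^+>0,\ P^->0\}$ matters. There $\rho_i=p_i$, so by \eqref{p1} it suffices to show $\iint_\Omega P^3\ls\delta$. Take $g(y)=\frac12\max(y,0)^2$ in \eqref{chain} and add the two equations. Up to $\N$, the right side vanishes outside $\Omega$. On $\Omega$ it equals
\[
\Delta(b-m^+m^-\Delta)-\tfrac12\kappa_i\bigl((P^+)^2p_i^-+(P^-)^2p_i^+\bigr)+O(P^4)\le-c\Delta^2-cP^2(P-|\Delta|)+CP^4 .
\]
This is at most $-cP^3$, because $P\ls\delta$. Integration finishes the proof.
\end{proof}

Our first main result is the following.

\begin{theorem}[Genuinely nonlinear case]\label{T1}
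Assume \eqref{sub} and $\kappa_i>0$ for all $i$. There are $\delta_0,C>0$, depending only on $f$ and $u^*$, with the following property. If $u_0$ satisfies \eqref{small} with $\delta\le\delta_0$, then \eqref{JX}--\eqref{data} has a unique global bounded solution for each $\varepsilon>0$. For all $t,\varepsilon,\varepsilon'>0$:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item (BV bound). $\TV(u^\varepsilon(t))+\TV(v^\varepsilon(t))\le C\delta$.
\item (Dependence on $\varepsilon$). $\|u^\varepsilon(t)-u^{\varepsilon'}(t)\|_{L^1}\le C\delta\sqrt t\,\bigl|\sqrt\varepsilon-\sqrt{\varepsilon'}\bigr|$.
\item (Convergence rate). $\|u^\varepsilon(t)-\cS_tu_0\|_{L^1}+\|v^\varepsilon(t)-f(\cS_tu_0)\|_{L^1}\le C\delta\sqrt{\varepsilon t}$.
\end{enumerate}
\end{theorem}

\subsection{The $L^1$ estimate of $\partial_\varepsilon u^\varepsilon$}

For $u_0'\in C_c^\infty$ the solution of \eqref{JX} is smooth in $\varepsilon$. In the rescaled variables, $z^\pm=\varepsilon\partial_\varepsilon U^\pm$ solves \eqref{lin} with forcing $\mp R$ and zero data. Moreover,
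\begin{equation}\label{scale}
\|\partial_\varepsilon u^\varepsilon(\varepsilon T)\|_{L^1}=\|(z^++z^-)(T)\|_{L^1}.
\end{equation}
Given a row vector $\phi_T\in C_c^\infty$ with $|\phi_T|\le1$, let $\Phi$ solve the backward problem
\[
\Phi_{tt}-\Phi_{xx}=\Phi_t+\Phi_xA(u),\qquad\Phi(T)=0,\quad\Phi_t(T)=-\phi_T .
\]
Put $\psi^\pm=\frac12(\Phi_x\mp\Phi_t)$ and $\phi^\pm=\Phi\pm2\psi^\pm$. Then $\phi^\pm(T)=\phi_T$ and
\begin{equation}\label{adj}
\begin{gathered}
D_\pm\phi^\pm=(\phi^\pm-\phi^\mp)M^\mp,\qquad D_\pm\psi^\pm=\psi^\pm M^\mp-\psi^\mp M^\pm,\\
\phi^+-\phi^-=2\Phi_x=2(\psi^++\psi^-).
\end{gathered}
\end{equation}
We write $\phi_i^\pm=\phi^\pm r_i(u)$, $\psi_i^\pm=\psi^\pm r_i(u)$ and $|\psi|=\sum_i|\psi_i|$.

\begin{lemma}\label{dual}
For every $T>0$ we have $|\phi^\pm|+|\psi|\ls1$ on $[0,T]\times\R$, and
\[
\Bigl|\int\phi_T\,(z^++z^-)(T)\,dx\Bigr|\ls\delta\sqrt T+\int_0^T\!\!\int|p||\psi| .
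\]
\end{lemma}

\begin{proof}
The system for $\phi^\pm$ is the adjoint of \eqref{lin}, so \eqref{B4} gives $|\phi^\pm|\ls1$. From $\Phi-\Phi_t=\frac12(\phi^++\phi^-)$ we get $|\Phi|\ls\min(1,T)$, and then $|\psi|\ls1$. Since $2R_x=u_{xx}-u_{tt}$, duality yields
\[
\int\phi_T\,(z^++z^-)(T)\,dx=-2\int_0^T\!\!\int\Phi_xR=\int(\Phi u_t)(0)\,dx+\int_0^T\!\!\int(\Phi_tu_t-\Phi_xu_x).
\]
Now use \eqref{B1}, \eqref{B3} and $\min(1,T)\le\sqrt T$.
\end{proof}

\subsection{$L^2$ estimate for $\phi$}

With the time weight $\chi(t)=(T-t)/H$, define the finite quantities
\[
\cT=\sum_i\iint\chi\,\hat p_i|\psi_i|^2,\qquad
\cD=\sum_{\kappa_i>0}\iint\chi\,|p_i||\psi_i|^2,\qquad
\cQ=\iint\chi\,|p|^2|\psi|^2 .
\]
Both $L^2$ estimates come from one identity. If
\begin{equation}\label{form}
D_\pm\theta^\pm=m^\mp(\theta^\pm-\theta^\mp)+S^\pm,\qquad D_\pm\rho^\pm=\pm Q\rho+\nu^\pm,
\end{equation}
then the product rule gives
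\begin{equation}\label{id}
\sum_\pm D_\pm\bigl(\rho^\pm(\theta^\pm)^2\bigr)=(m^-\rho^++m^+\rho^-)(\theta^+-\theta^-)^2+\sum_\pm\bigl(\nu^\pm(\theta^\pm)^2+2\rho^\pm\theta^\pm S^\pm\bigr).
\end{equation}
By \eqref{adj} and \eqref{p2}, the following two bounded pairs satisfy the first equation in \eqref{form}:
\begin{equation}\label{two}
\begin{aligned}
\theta^\pm&=\phi_i^\pm,&\qquad S^\pm&=\pm2p_i^\mp\phi^\pm r_i'+O(\hat p_i+P^2)+\N;\\
\theta^\pm&=\psi_i^\pm/m^\pm,& S^\pm&=O(|p||\psi|)+\N .
\end{aligned}
\end{equation}
Since $\phi_i^+-\phi_i^-=2(\psi_i^++\psi_i^-)$, the sum of the two values of $(\theta^+-\theta^-)^2$ is comparable to $|\psi_i|^2$.

\begin{lemma}\label{first}
If $\rho$ is an admissible weight for the family $i$, then
\[
\iint\chi\,|\rho||\psi_i|^2\ls\delta+\cT .
\]
\end{lemma}

\begin{proof}
Add the identities \eqref{id} for the two pairs \eqref{two}. The terms containing $\nu^\pm=\pm E+\N$ are $O(|\rho|P|\psi|)+\N$. So are the terms containing $S^\pm$ for the second pair. For the first pair they equal
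\[
4\bigl(\rho^+p_i^-\,\phi_i^+\phi^+r_i'-\rho^-p_i^+\,\phi_i^-\phi^-r_i'\bigr)+\N .
\]
This is again $O(|\rho|P|\psi|)+\N$, by \eqref{adm} and $|\phi^+-\phi^-|\ls|\psi|$.

Multiply by $\chi$ and integrate. The left side of \eqref{id} contributes $O(\delta)$, because $\|\rho(t)\|_{L^1}\ls\delta$. Hence
\[
\iint\chi|\rho||\psi_i|^2\ls\delta+\Bigl(\iint|\rho|P^2\Bigr)^{1/2}\Bigl(\iint\chi|\rho||\psi|^2\Bigr)^{1/2}
\ls\delta+\delta^{1/2}\Bigl(\iint\chi|\rho||\psi_i|^2+\cT\Bigr)^{1/2}.
\]
Young's inequality gives the result.
\end{proof}

\subsection{$L^2$ estimate for $\psi$}

Let $K$ be a large constant, to be fixed later, and assume that $K\delta$ is small. The implied constants below do not depend on $K$. The weight in the next proof is a two-velocity version of Goodman's transversal weight \cite{Go}, with an additional part that detects shocks.

\begin{lemma}\label{second}
Let $\xi^\pm$ be Lipschitz, with $|\xi-\psi_i|\ls|p|$ and
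\begin{equation}\label{FG}
D_+\xi^++D_-\xi^-=F+\N,\qquad D_-\xi^--Q\xi=G+\N .
\end{equation}
Then, with $\rho_i^\pm=\max(p_i^\pm,0)$,
\[
\iint\chi\bigl(\kappa_i|p_i|+K\hat p_i\bigr)|\xi|^2\ls K\delta+\iint\chi\Bigl(\bigl(\kappa_i|\rho_i|+P^2\bigr)|\xi|^2+|\xi||F|+G^2\Bigr).
\]
\end{lemma}

\begin{proof}
Solve
\[
L^\pm\alpha=|p_i|(1-\alpha^\pm),\qquad L^\pm\beta=\hat p_i,\qquad\alpha(t_0)=\beta(t_0)=0 .
\]
Then $0\le\alpha^\pm\le1$ by comparison, and $0\le\beta^\pm\ls\delta$ by Lemma \ref{trans}. Put $a=\alpha+K\beta$ and $w^\pm=1-e^{-a^\pm}$. We have $a^\pm\le2$ and $\alpha^\pm/2\le w^\pm\le a^\pm$. Concavity gives
\begin{equation}\label{Lw}
L^\pm w\ge c\bigl(|p_i|(1-\alpha^\pm)+K\hat p_i+(w^+-w^-)^2\bigr).
\end{equation}

First take $\rho^\pm=m^\pm a^\pm$ in \eqref{form}. Then $\nu^\pm=m^\pm L^\pm a+a^\pm D_\pm m^\pm=O(K|p|)+\N$, so $\|\rho(t)\|_{L^1}\ls K\delta H$. Integrating \eqref{id} for the pairs \eqref{two}, without a time weight, gives $\iint|a||\psi_i|^2\ls K\delta H$. Hence
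\begin{equation}\label{low}
\frac1H\iint|w||\xi|^2\ls K\delta .
\end{equation}

Next use \eqref{id} with $\rho^\pm=m^\pm w^\pm$ and $\theta^\pm=y^\pm:=\xi^\pm/m^\pm$. It becomes
\begin{align}
\sum_\pm D_\pm\bigl(m^\pm w^\pm(y^\pm)^2\bigr)={}&m^+m^-|w|(y^+-y^-)^2+\sum_\pm\bigl(m^\pm L^\pm w-w^\pm D_\pm m^\pm\bigr)(y^\pm)^2\notag\\
&+2w^+y^+F-2\bigl(w^+(y^+-y^-)+y^-(w^+-w^-)\bigr)G+\N .\label{id2}
\end{align}
At the cost of $CG^2$, the term containing $G$ is absorbed by half of the first term and by the square in \eqref{Lw}. By \eqref{p2} and \eqref{Lw}, for large $K$ the remaining coefficient of $(y^\pm)^2$ is at least
\[
c|p_i|(1-\alpha^\pm)-\kappa_iw^\pm p_i^\mp+cK\hat p_i-CP^2+\N .
\]

Suppose that $\kappa_i>0$ and both $p_i^\pm$ are negative. Then the first two terms are at least $c\bigl(|p_i^\mp|+(1-\alpha^\pm)|p_i^\pm|\bigr)$. The missing product satisfies
\[
\alpha^\pm|p_i^\pm|(y^\pm)^2\le2|p_i^\pm|(y^\mp)^2+C\delta\,w^\pm(y^+-y^-)^2 ,
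\]
so all of $|p_i||\xi|^2$ is controlled there. If both $p_i^\pm$ are positive, then $|p_i|=|\rho_i|$. On the remaining set $|p_i|=\N$. Thus, for either type of field, the right side of \eqref{id2} is at least
\[
c\bigl(\kappa_i|p_i|+K\hat p_i\bigr)|\xi|^2-C\Bigl(\bigl(\kappa_i|\rho_i|+P^2\bigr)|\xi|^2+|\xi||F|+G^2\Bigr)+\N .
\]
Multiply by $\chi$ and integrate. Since $w(t_0)=0$ and $\chi(T)=0$, the left side of \eqref{id2} is bounded by \eqref{low}.
\end{proof}

The choice $\xi=\psi_i$ would leave self-interaction terms of size $|p_j||\psi_j|$ in $F$. We remove them by a gradient correction. Put
\[
c_{jk}=l_k\,Dr_i\,r_j,\qquad V_j=p_j^++p_j^-,\qquad\Psi_k=\psi_k^++\psi_k^- .
\]
Up to terms $O(|p|^2|\psi|)+\N$, equations \eqref{B1}, \eqref{B2} and \eqref{adj} give
\begin{align*}
D_\pm\psi_i^\pm&=\mp Q\psi_i\pm2\sum_{j,k}c_{jk}\psi_k^\pm p_j^\mp,\\
D_+(\psi_k^+p_j^+)-D_-(\psi_k^-p_j^-)&=\Psi_kQ_{\lambda_j}p_j-V_jQ_{\lambda_k}\psi_k
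=\psi_k^+p_j^--\psi_k^-p_j^++\tfrac12(\lambda_j-\lambda_k)V_j\Psi_k .
\end{align*}
Therefore the corrected pair
\begin{equation}\label{xi}
\xi^\pm=\psi_i^\pm\mp2\sum_{j,k}c_{jk}\psi_k^\pm p_j^\pm
\end{equation}
satisfies $|\xi-\psi_i|\ls|p||\psi|$, and \eqref{FG} holds with
\begin{equation}\label{FG1}
F=\sum_{j\ne k}c_{jk}(\lambda_k-\lambda_j)V_j\Psi_k+O(|p|^2|\psi|),\qquad G=O(|p||\psi|).
\end{equation}

\begin{lemma}\label{gnl}
If $\kappa_i>0$, then
\[
\iint\chi\bigl(|p_i|+K\hat p_i\bigr)|\psi_i|^2\ls K\delta+\cT+\sqrt{\cD\cT}+\cQ .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{second} to \eqref{xi}. Replacing $\xi$ by $\psi_i$ costs $C\cQ$, since $K|p|\ls1$. Lemmas \ref{rar} and \ref{first} bound the term containing $\rho_i$. For $j\ne k$, the integral of $\chi|\psi_i||p_j||\psi_k|$ is $O(\cT)$ if $j\ne i$, and $O(\sqrt{\cD\cT})$ if $j=i$. All other terms are $O(\cQ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
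Assume first that $u_0'\in C_c^\infty$. Part (i) follows from \eqref{B1}, \eqref{B3} and $v_x=-u_t$.

Since all fields are genuinely nonlinear, $\cQ\ls\delta(\cD+\cT)$. Summing Lemma \ref{gnl} over $i$ gives
\begin{equation}\label{close}
\cD+K\cT\le C\bigl(K\delta+\cT+\sqrt{\cD\cT}+\delta\cD\bigr).
\end{equation}
Fix $K$ large and then $\delta_0$ small. We obtain $\cD+\cT\ls\delta$. The Cauchy--Schwarz inequality and \eqref{B3} now give
\begin{equation}\label{half}
\int_{T-H}^{T-H/2}\!\!\int|p||\psi|\ls\delta\sqrt H,\qquad1\le H\le T .
\end{equation}
Sum over those $H=T,T/2,T/4,\dots$ that are at least $1$. The remaining time interval has length at most $\min(1,T)$, and $|\psi|\ls1$ on it. Hence $\int_0^T\!\int|p||\psi|\ls\delta\sqrt T$. Taking the supremum over $\phi_T$ in Lemma \ref{dual} and using \eqref{scale}, we find
\[
\|\partial_\varepsilon u^\varepsilon(t)\|_{L^1}\ls\delta\sqrt{t/\varepsilon}.
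\]
Integration in $\varepsilon$ proves (ii). Letting $\varepsilon'\to0$ and using Lemma \ref{limit} gives the first half of (iii).

In the rescaled variables, $R_t+R=\frac12(Au_t+u_x)$ and $R(0)=0$, so $\|R(t)\|_{L^1}\ls\delta\min(1,t)$. In the original variables this reads $\|v^\varepsilon-f(u^\varepsilon)\|_{L^1}\ls\delta\min(\varepsilon,t)$, which completes (iii).

Finally, approximate a general $u_0$ in $L^1_{\rm loc}$ by data that satisfy \eqref{small} and have derivatives in $C_c^\infty$. For fixed $\varepsilon$ the corresponding solutions are uniformly bounded. Gronwall's inequality on backward light cones shows that they converge in $L^1_{\rm loc}$, and also that bounded solutions are unique. The three estimates pass to the limit by lower semicontinuity and Lemma \ref{limit}.
\end{proof}

\section{The case with linearly degenerate fields}

\subsection{The contact waves}

Let $\kappa_i\equiv0$. A diffusing contact wave has gradient of size $t^{-1/2}$ on an interval of length $t^{1/2}$, so $\iint P^3$ can grow logarithmically. We therefore cannot use $|p_i^\pm|$ as a weight. We use instead
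\[
g_1(y)=y^2,\qquad g_2(y)=2h\Bigl(\sqrt{1+|y|/h}-1\Bigr),\qquad h=H^{-1/2}.
\]
Note that $g_2(y)$ is comparable to $\min\bigl(|y|,\sqrt{h|y|}\bigr)$. The proof below combines a bounded multiplier, as in the theory of parabolic equations with $L^1$ sources \cite{BG}, with an interaction functional of Bony's type \cite{Bo}.

\begin{lemma}[Properties of the contact waves]\label{cont}
If $\kappa_i\equiv0$, then $\rho^\pm=m^\pm g(P^\pm)$ is an admissible weight for $g=g_1$ and for $g=g_2$. Moreover,
\begin{equation}\label{ld}
\Delta^2+P^4=\N,\qquad\iint\frac{P^2}{g_2(P)}\ls\delta H .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=g_1$ in the first case and $\eta(y)=|y|-g_2(y)$ in the second. Then $\eta$ is $C^2$ and convex, with $\eta''=2$ or $\eta''=(2h)^{-1}(1+|y|/h)^{-3/2}$, respectively. In both cases, for $0\le y\le1$,
\begin{equation}\label{gp}
\begin{gathered}
0\le yg'\le2g,\qquad|\eta-y\eta'|=|g-yg'|\le g,\\
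y^2\eta''(y/2)\ls g(y),\qquad g^2/\eta''\ls y^2g+y/H .
\end{gathered}
\end{equation}
Set $J=\bigl(\eta'(P^+)-\eta'(P^-)\bigr)\Delta$. Then $J\ge\eta''(P)\Delta^2$. Since $P/H=\N$, Young's inequality and \eqref{gp} give
\begin{equation}\label{gD}
g(P)|\Delta|\ls J+P^2g(P)+\N .
\end{equation}
We also have
\begin{equation}\label{bJ}
|b|\,|\eta'(P^+)-\eta'(P^-)|\le\tfrac12m^+m^-J+CP^2g(P).
\end{equation}
This is clear if $2|b|\le m^+m^-|\Delta|$. Otherwise $|\Delta|\le CP^2\le P/2$, and the left side is $O(P^4\eta''(P/2))$.

Apply \eqref{chain} to $\eta$, add the two equations and integrate. Using \eqref{bJ} and \eqref{p2} with $\kappa_i=0$, we obtain
\begin{equation}\label{J}
\iint J\ls\delta+\iint P^2g(P).
\end{equation}

The converse inequality, of Nash type, comes from the $L^1$ bound. Let $Y=\int_{-\infty}^x|p_i|\,dx'=O(\delta)$. Since $D_+|p_i^+|+D_-|p_i^-|=\N$, we have
\[
D_\pm Y=\pm2|p_i^\mp|+O(\omega(t)),\qquad\text{where }\int\omega\,dt\ls\delta .
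\]
Also $D_\pm P^\pm=O(|\Delta|+P^2)+\N$. With $\bar g(y)=|y|g(y)$ it follows that
\begin{align*}
D_+\bigl(Y\bar g(P^+)\bigr)-D_-\bigl(Y\bar g(P^-)\bigr)={}&2|p_i^-|\bar g(P^+)+2|p_i^+|\bar g(P^-)\\
&+O\bigl(\delta g(P)(|\Delta|+P^2)\bigr)+\N .
\end{align*}
The first two terms on the right add up to at least $c(P-|\Delta|)Pg(P)$. Integrating, and using $P\ls\delta$ and \eqref{gD}, we get
\begin{equation}\label{nash}
\iint P^2g(P)\ls\delta+\delta\iint\bigl(J+P^2g(P)\bigr).
\end{equation}
By \eqref{gD}, \eqref{J} and \eqref{nash}, the functions $J$, $P^2g(P)$ and $g(P)|\Delta|$ are of type $\N$. For $g_1$ this is the first part of \eqref{ld}. The second part follows from $P^2/g_2(P)\ls P+HP^2g_2(P)$.

It remains to check \eqref{adm} where $P^+P^->0$. By \eqref{chain},
\[
D_\pm\rho^\pm\mp Q\rho=\pm g'(P^\pm)b-m^+m^-\Bigl(g(P^\mp)-g(P^\pm)-g'(P^\pm)(P^\mp-P^\pm)\Bigr)+\N .
\]
On each half-line $|g''|=\eta''$, so the bracket has modulus at most $J$. By \eqref{bJ}, the two functions $g'(P^\pm)b$ differ by $\N$. Let $E$ be the one for which $|P^\pm|=P$. Then $|E|\ls Pg(P)\ls|\rho|P$. Finally, $0\le yg'\le2g$ implies
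\[
|g(P^+)P^--g(P^-)P^+|\le3g(P)|\Delta|=\N .\qedhere
\]
\end{proof}

Our second main result is the following.

\begin{theorem}[General case and optimality]\label{T2}
Assume \eqref{sub} and \eqref{Lax}. Then all conclusions of Theorem \ref{T1} hold. Moreover, there is $c>0$ with the following property. Whenever $0<\delta\le\delta_0$ and $0<\varepsilon\le\delta^2t$, some smooth $u_0$ satisfying \eqref{small} has
\begin{equation}\label{lower}
\|u^\varepsilon(t)-\cS_tu_0\|_{L^1}\ge c\,\delta\sqrt{\varepsilon t}.
\end{equation}
\end{theorem}

\subsection{The interaction with the other families}

For $\kappa_i\equiv0$ we have no bound on $\iint\chi|p_i||\psi_i|^2$. The terms with $j=i$ in \eqref{FG1} must therefore be removed. Their sum is $V_i\Phi_x(A-\lambda_i)r_i'$, which is present when the integral curves of $r_i$ are not straight. With $\xi$ as in \eqref{xi}, we make the second correction
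\[
\tilde\xi^\pm=\xi^\pm+p_i^\pm\phi^\pm r_i' .
\]

\begin{lemma}\label{corr}
If $\kappa_i\equiv0$, then $|\tilde\xi-\psi_i|\ls|p||\psi|+P$, and $\tilde\xi$ satisfies \eqref{FG} with
\[
|F|\ls\sum_{j\ne i}\sum_{k\ne j}|p_j||\psi_k|+|p|^2|\psi|+P^3,\qquad|G|\ls|p||\psi|+|\Delta|+P^2 .
\]
\end{lemma}

\begin{proof}
Let $\gamma^\pm=p_i^\pm\phi^\pm r_i'$. By \eqref{B1}, \eqref{p1} and \eqref{adj},
\[
D_\pm\gamma^\pm=\pm(Qp_i+b)\phi^\pm r_i'\pm2p_i^\pm\Phi_xM^\mp r_i'\pm2p_i^+p_i^-\phi^\pm Dr_i'\,r_i+O(P^3)+\N .
\]
Add the two equations, and use $\phi^+-\phi^-=2\Phi_x$ and
\[
2\bigl((Qp_i)I+p_i^+M^--p_i^-M^+\bigr)=V_i(\lambda_i-A).
\]
The result is
\[
D_+\gamma^++D_-\gamma^-=V_i\Phi_x(\lambda_i-A)r_i'+O(P^2|\psi|+P^3)+\N .
\]
Its first term cancels the terms with $j=i$ in \eqref{FG1}. The bound for $G$ holds because both $D_-\gamma^-$ and $Q\gamma$ are $O(|\Delta|+P|\psi|+P^2)+\N$.
\end{proof}

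\subsection{$L^2$ estimate for $\psi$ and the convergence rate}

We prove the first assertion of Theorem \ref{T2}. For $\kappa_i\equiv0$, apply Lemma \ref{second} to $\tilde\xi$. By Lemma \ref{corr}, \eqref{p3}, \eqref{ld} and $P^3|\psi|\le P^2|\psi|^2+P^4$,
\[
P^2|\tilde\xi|^2+|\tilde\xi||F|+G^2\ls\sum_k\hat p_k|\psi_k|^2+|p|^2|\psi|^2+\N .
\]
Likewise $K\hat p_i|\tilde\xi-\psi_i|^2\ls|p|^2|\psi|^2+\N$. Hence
\begin{equation}\label{ldT}
K\iint\chi\,\hat p_i|\psi_i|^2\ls K\delta+\cT+\cQ .
\end{equation}
In addition, Lemmas \ref{first} and \ref{cont} give
\begin{equation}\label{ldD}
\iint\chi\bigl(P^2+g_2(P)\bigr)|\psi_i|^2\ls\delta+\cT .
\end{equation}
The term containing $P^2$, summed over the linearly degenerate families, shows that $\cQ\ls\delta+\cT+\delta\cD$. Adding \eqref{ldT} for these families to Lemma \ref{gnl} for the others, we recover \eqref{close}. Thus $\cD+\cT\ls\delta$ again.

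This bounds every product $|p_j||\psi_k|$ in \eqref{half}, except those with $j=k=i$ and $\kappa_i\equiv0$. For these, \eqref{ld} and \eqref{ldD} give
\[
\int_{T-H}^{T-H/2}\!\!\int P|\psi_i|\le\Bigl(\iint\frac{P^2}{g_2(P)}\Bigr)^{1/2}\Bigl(2\iint\chi\,g_2(P)|\psi_i|^2\Bigr)^{1/2}\ls\delta\sqrt H .
\]
So \eqref{half} holds. The rest of the proof of Theorem \ref{T1} did not use genuine nonlinearity, and (i)--(iii) follow.

\subsection{Optimality of the rate}

We now prove \eqref{lower}. Fix $t>0$ and $\varepsilon\le\delta^2t$. Put $\ell=\sqrt{\varepsilon t}$ and $\sigma=c_2\sqrt{\varepsilon/t}\le\delta$, where $c_2\le1$ is chosen below. Fix $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$ and $\TV(\theta)=1$, and consider first
\[
u_0(x)=u^*+\sigma\theta(x/\ell)\,r_1(u^*).
\]
Let $(\bar u^\varepsilon,\bar v^\varepsilon)$ solve \eqref{JX}--\eqref{data} for the affine flux $\bar f(u)=f(u^*)+A(u^*)(u-u^*)$. Put $E=(f-\bar f)(u^\varepsilon)$. The corrected difference $(\tilde u,\tilde v)=(u^\varepsilon-\bar u^\varepsilon,\ v^\varepsilon-\bar v^\varepsilon-E)$ vanishes initially and solves
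\[
\tilde u_t+\tilde v_x=-E_x,\qquad\tilde v_t+\tilde u_x=\varepsilon^{-1}\bigl(A(u^*)\tilde u-\tilde v\bigr)-E_t .
\]
By (i), $\|E_x\|_{L^1}+\|E_t\|_{L^1}\ls\sigma^2$. Diagonalizing $A(u^*)$ and using \eqref{kato}, we obtain
\begin{equation}\label{nl}
\|u^\varepsilon(t)-\bar u^\varepsilon(t)\|_{L^1}\ls\sigma^2t=c_2\sigma\ell .
\end{equation}
For this datum, the bound $C\sigma^2t$ holds for every relaxation parameter. So it also holds for the limits $\cS_tu_0$ and $u_0(\cdot-\lambda t)$, where $\lambda=\lambda_1^*$.

Write $\bar u^\varepsilon=u^*+\vartheta\,r_1(u^*)$. By \eqref{wave}, the Fourier transform of $\vartheta$ satisfies
\[
\varepsilon\hat\vartheta_{tt}+\hat\vartheta_t+(\mathrm i\lambda k+\varepsilon k^2)\hat\vartheta=0,\qquad\hat\vartheta_t(0)=-\mathrm i\lambda k\,\hat\vartheta(0).
\]
Take $k=1/\ell$, so that $\varepsilon k\le\delta$ and $\varepsilon k^2t=1$. The characteristic roots are
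\[
s_1=-\mathrm i\lambda k-\varepsilon(1-\lambda^2)k^2+O(\varepsilon^2k^3),\qquad s_2=-\varepsilon^{-1}-s_1,
\]
and the second mode has relative amplitude $O(\varepsilon^2k^2)$. Hence
\[
|\hat\vartheta(t,k)|\le\bigl(e^{-(1-\lambda^2)}+C\delta\bigr)|\hat\vartheta(0,k)|,\qquad|\hat\vartheta(0,k)|=\sigma\ell\,|\hat\theta(1)|\ge c\sigma\ell .
\]
Translation preserves the modulus of the Fourier transform. For small $\delta_0$ we conclude that
\[
\|\bar u^\varepsilon(t)-u_0(\cdot-\lambda t)\|_{L^1}\ge c\sigma\ell .
\]
Choosing $c_2$ small in \eqref{nl} gives $\|u^\varepsilon(t)-\cS_tu_0\|_{L^1}\ge c\sigma\ell$.

Finally, place $\lfloor\delta/\sigma\rfloor$ copies of this bump at mutual distances greater than $2t$. The new datum satisfies \eqref{small}. Signals travel with speed at most $1$, both in \eqref{JX} and in its limit, so the errors of the copies add. Their sum is at least $c\delta\ell$. This proves \eqref{lower} and completes the proof of Theorem \ref{T2}. \qed

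\end{document}
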